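\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\LL}{\mathcal L}
\newcommand{\JJ}{\mathcal J}
\newcommand{\SSS}{\mathcal S}
\newcommand{\Arg}{\operatorname{Arg}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{The monodromy group of a nonconfluent hypergeometric system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the monodromy group of a nonconfluent hypergeometric system in any number of variables. The solution space is identified with a quotient of a Laurent polynomial ring. The group is generated by finitely many explicit operators: multiplications by monomials, a division with remainder for each wall of the secondary fan, and a twist for each non-splitting flag. This holds for every regular $A$-hypergeometric system with semi-nonresonant parameter, and for the series solutions of Horn systems with generic parameters. The proof rests on a set of generators for the fundamental group of the complement of the singular hypersurface. In two variables we also prove Beukers' conjecture that the local monodromies generate the whole group when there is a Mellin--Barnes basis.
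\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Levelt, the monodromy group of an ordinary hypergeometric equation is generated by two companion matrices. The work of Beukers and Heckman \cite{BH} starts from this fact. In several variables no such description has been available. The local solutions are well understood, but the singular locus is a highly singular discriminant, and little is known about the fundamental group of its complement \cite{FM}. Sadykov and Tanab\'e \cite{ST}, who study the bivariate systems whose monodromy splits into characters, name the determination of the monodromy group of a general hypergeometric system as an open problem.

We solve this problem for nonconfluent systems (Theorem~\ref{main}). Such a system is given by lattice vectors $b_1,\dots,b_n$ with zero sum and by parameters $\gamma_1,\dots,\gamma_n$. To each chamber of the arrangement spanned by the $b_i$ we attach a quotient of a Laurent polynomial ring, which we identify with the solution space. The monodromy group is then generated by operators of three kinds:
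\begin{itemize}
\item multiplications by monomials;
\item a division with remainder for each wall between two chambers;
\item a twist $f\mapsto f-Q\chi(f)$ for each non-splitting flag of subspaces, where $Q$ is a product of binomials and $\chi$ is an iterated constant term.
\end{itemize}
All of them are defined over $\Z[e^{\pm2\pi\ii\gamma_1},\dots,e^{\pm2\pi\ii\gamma_n}]$. No condition is imposed on the vectors $b_i$. For $A$-hypergeometric systems the theorem covers all nonresonant parameters and a representative of every class of parameters modulo the lattice. It includes the resonant systems satisfied by the periods of Calabi--Yau hypersurfaces in toric varieties.

Generators were known for several classical families, such as Lauricella's $F_D$ \cite{DM} and $F_C$ \cite{Go}. For systems with a basis of Mellin--Barnes integrals, Beukers \cite{Be2} computed the subgroup generated by the local monodromies and conjectured that it is the whole group. Forsg\aa rd and Matusevich \cite{FM} compared the groups of different configurations. The most general complete result known to us is that of \v Spenko and Van den Bergh \cite{SV}. It treats nonresonant quasi-symmetric systems, whose singular locus is a toric hyperplane arrangement.

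Operators of the first two kinds are not new. The connection formula across a wall goes back to Horja \cite{Ho} and Borisov and Horja \cite{BoH} (see also \cite{MH}), and its description by windows to \cite{HHP}. The corresponding loops near the toric boundary are studied in \cite{DKK,Ki}. These loops do not generate in general (Example~\ref{ex}), because several branches of the discriminant may meet the boundary at one point; the multiplicities are the subject of \cite{HK,HZ}. Our twists have the shape that mirror symmetry predicts, in $K$-theory, for a loop around a component of the discriminant \cite{Ho,AHK,APW}. The main new step is to find a set of loops that does generate (Theorem~\ref{gen}). We then move each additional loop to the boundary of a domain of convergence, where Stirling's formula computes its action (Proposition~\ref{twist}).

As an application we prove Beukers' conjecture in two variables (Corollary~\ref{beukers}). We do not settle it in more variables. We also do not give relations for the fundamental group, nor treat parameters that fail to be semi-nonresonant.

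\section{Notation, definitions and preliminaries}

Let $N$ be a lattice of rank $r$ with dual $M$. Let $b_1,\dots,b_n\in N$ be nonzero vectors which span $N_\R$ and satisfy the nonconfluency condition $\sum b_i=0$. We write:

\smallskip
$\ell_i(s)=\langle b_i,s\rangle$ and $a_i(s)=\ell_i(s)+\gamma_i$, for $s\in M_\C$ and $\gamma\in\C^n$;

$T=N_\C/2\pi\ii N$, with points $x=e^u$ and monomials $x^s=e^{\langle u,s\rangle}$;

$c^b=e^{b\log c}\in T$, for $c\in\C^*$ and $b\in N$;

$T_F$ for the subtorus spanned by a rational subspace or cone $F\subset N_\R$;

$\Lambda=\Z[t_1^{\pm1},\dots,t_n^{\pm1}]$ and $R=\Lambda[N]$, with monomials $z^b$, $b\in N$;

$q_i=t_iz^{b_i}$, which becomes $e^{2\pi\ii a_i(s)}$ for $t_i=e^{2\pi\ii\gamma_i}$ and $z=e^{2\pi\ii s}$;

$h(m)=\sum_i\ell_i(m)\log|\ell_i(m)|$, for $m\in M_\R$.

\begin{definition}
The \emph{hypergeometric system} with parameter $\gamma$ consists of the equations
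\begin{equation}\label{sys}
\prod_{\ell_i(m)>0}[a_i(\theta)]_{\ell_i(m)}\,\varphi
=x^m\prod_{\ell_i(m)<0}[a_i(\theta)]_{-\ell_i(m)}\,\varphi,\qquad m\in M,
\end{equation}
where $\theta x^s=s\,x^s$ and $[a]_k=a(a-1)\cdots(a-k+1)$.
\end{definition}

Suppose that the $b_i$ generate $N$, and let $A$ be their Gale dual. Then $\varphi$ satisfies \eqref{sys} if and only if $y^\gamma\varphi(\prod y_i^{b_i})$ satisfies the $A$-hypergeometric system with parameter $A\gamma$ \cite{GKZ}. Up to monomial factors, every regular $A$-hypergeometric system arises in this way. We denote by $\LL_\gamma$ the local system of solutions of \eqref{sys}.

If the $b_i$ generate a proper sublattice, its torus covers $T$, and we let $\LL_\gamma$ be the direct image of the local system on that torus. We realize it by the sums of translates $\varphi(u+2\pi\ii b)$, $b\in N$.

The equations \eqref{sys} with $m$ in a basis of $M$ form the Horn system of the Ore--Sato coefficient $\prod\Gamma(-a_i(s))$. For $r=2$ and generic $\gamma$, its solution space is the direct sum of $\LL_\gamma$ and a space of Puiseux polynomials, on which the monodromy is diagonal \cite[Section~3]{ST}.

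\begin{definition}
A \emph{circuit} is a relation $\sum c_ib_i=0$ with coprime integer coefficients and minimal support. The parameter $\gamma$ is \emph{totally nonresonant} if $\sum c_i\gamma_i\notin\Z$ for all circuits. It is \emph{semi-nonresonant} if $\sum c_i\gamma_i\notin\Z_{\ge0}$ for all circuits with nonnegative coefficients. We call $\gamma$ \emph{admissible} if it is totally nonresonant, or if it is semi-nonresonant and the $b_i$ generate $N$.
\end{definition}

Every nonresonant $\gamma$ is semi-nonresonant, and so is every $\gamma$ with all $\operatorname{Re}\gamma_i<0$. For semi-nonresonant parameters the rank of the $A$-hypergeometric system is the normalized volume of $A$, by a theorem of Adolphson \cite[Section~5]{Ad}.

\begin{definition}
A \emph{flat} is a subspace $F\subset N_\R$ spanned by some of the $b_i$; the zero subspace is included. Put $\kappa_F=\sum_{b_i\in F}b_i$. For a proper flat $F$, the Horn--Kapranov map is
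$$
\psi_F(\lambda)=\prod_{b_i\notin F}\ell_i(\lambda)^{b_i}\in T/T_F,\qquad\lambda\in F^\perp_\C .
$$
It is homogeneous of degree zero. Let $E_F\subsetneq T$ be the preimage of the closure of its image. Let $D$ be the union of those $E_F$ which are hypersurfaces, and put $U=T\setminus D$.
\end{definition}

The first part of the next lemma is due to Kapranov \cite{Kap}.

\begin{lemma}\label{sing}
{\rm(1)} If $E_F$ is a hypersurface, its tangent hyperplane at $\psi_F(\lambda)$ is $\lambda^\perp$ for general $\lambda$. Hence $\psi_F$ maps $\mathbb P(F^\perp)$ birationally onto $E_F/T_F$, and $E_F$ determines $F$.

{\rm(2)} The system \eqref{sys} is nonsingular outside the union of the $E_F$. Suppose that $E_0$ is a hypersurface. Near a general point of $E_0$, the characteristic cycle contains only the zero section and the conormal bundle of $E_0$, the latter with multiplicity at most one.
\end{lemma}

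\begin{proof}
(1) For $\mu\in F^\perp$ we have $\langle d\log\psi_F(\mu),\lambda\rangle=\sum_i\ell_i(\mu)=0$.

(2) Let $(x,\lambda)$ be a characteristic point with $\lambda\ne0$, and let $F$ be spanned by the $b_i$ with $\ell_i(\lambda)=0$. The symbols of \eqref{sys} with $m\in F^\perp$ say that $x$ maps to $\psi_F(\lambda)$. Where $F=0$, the symbols cut out the reduced graph of $\psi_0$.
\end{proof}

A local system extends across subsets of codimension two, so $\LL_\gamma$ is a local system on $U$.

Fix a smooth complete toric variety $X\supset T$ whose fan refines the arrangement of hyperplane flats. For a cone $\sigma$ of the fan let $O_\sigma=T/T_\sigma$ be the corresponding orbit. Let $D_\sigma\subset O_\sigma$ be the union of the hypersurfaces among the $E_F/T_\sigma$ with $F\supset\sigma$, and put $O_\sigma^\circ=O_\sigma\setminus D_\sigma$. Bars denote closures in $X$.

\begin{lemma}\label{limits}
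{\rm(1)} Every point of $\overline E_F\cap O_\sigma$ lies in $E_{F'}/T_\sigma$ for some proper flat $F'\supset F\cup\sigma$. Consequently $\overline D\cap O_\sigma=D_\sigma$.

{\rm(2)} Suppose that $E_{F'}$ is a hypersurface, $\sigma\subset F'$, and $\overline E_F\supset E_{F'}/T_\sigma$ for some $F\subsetneq F'$. Then $\kappa_{F'}$ and the relative interior of $\sigma$ lie strictly on the same side of some hyperplane flat containing $F$.
\end{lemma}

\begin{proof}
(1) A point $p\in\overline E_F\cap O_\sigma$ is the limit, as $\epsilon\to0$, of an arc
$$
x(\epsilon)=y(\epsilon)\prod_{b_i\notin F}\ell_i(\lambda(\epsilon))^{b_i},\qquad
y(\epsilon)\in T_F,\quad\lambda(\epsilon)\in F^\perp_\C,\quad\lambda(0)\neq0 .
$$
The order $w\in N$ of this arc lies in the relative interior of $\sigma$. Let $F'$ be spanned by the $b_i$ with $\ell_i(\lambda(0))=0$. Modulo $T_{F'}$ the arc tends to $\psi_{F'}(\lambda(0))$. Hence $w\in F'$, so $\sigma\subset F'$ and $p\in E_{F'}/T_\sigma$. In particular the divisor $\overline D$ contains no orbit. It therefore meets $O_\sigma$ in a hypersurface, which must be $D_\sigma$.

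(2) Take $p$ general in $E_{F'}/T_\sigma$. Then the flat found in (1) is $F'$. Let $\epsilon^a\lambda_1$, with $a>0$, be the leading term of the restriction of $\lambda(\epsilon)$ to $F'$. Let $F''\supset F$ be spanned by the $b_i\in F'$ killed by $\lambda_1$. Modulo $T_{F''}$ the leading term of the arc is
$$
\epsilon^{a\kappa_{F'}}\prod_{b_i\notin F'}\ell_i(\lambda(0))^{b_i}\prod_{b_i\in F'\setminus F''}\lambda_1(b_i)^{b_i},
$$
so $w\equiv a\kappa_{F'}\bmod F''$.

Suppose that $\kappa_{F'}\in F''$. Then $\sigma\subset F''$, and the expression above is the image of $p$ in $T/T_{F''}$. It does not change when $\lambda(0)$ and $\lambda_1$ are rescaled separately, so such points $p$ form a set of codimension at least two. This contradicts the choice of $p$. Hence $\kappa_{F'}\notin F''$, and any hyperplane flat containing $F''$ but not $\kappa_{F'}$ will do.
\end{proof}

\begin{definition}
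A vector of a flat $F$ is \emph{regular in $F$} if every flat containing it contains $F$. The vectors regular in $N_\R$ form open cones, the \emph{chambers}. For such a vector $w$, let $\JJ(w)$ be the set of index sets $J$ such that $(b_j)_{j\in J}$ is a basis of $N_\R$ whose cone $C_J$ contains $w$. We put
$$
V_w=R\Big/\Big(\textstyle\prod_{i\in I}(1-q_i):\ I\text{ meets every }J\in\JJ(w)\Big).
$$
Its specialization at $t_i=e^{2\pi\ii\gamma_i}$ is a complex vector space $V_w(\gamma)$.
\end{definition}

The ring $V_w$ depends only on the cone of the secondary fan containing $w$.

\begin{lemma}\label{free}
The $\Lambda$-module $V_w$ is projective of rank $\nu=\sum_{J\in\JJ(w)}|\det J|$. For totally nonresonant $\gamma$, the space $V_w(\gamma)$ consists of the functions on the set
$$
Z_w=\{z\in\operatorname{Hom}(N,\C^*):\ q_j(z)=1\text{ for all $j$ in some }J\in\JJ(w)\}.
$$
For $z\in Z_w$, the set $J=J(z)$ consists of all $j$ with $q_j(z)=1$.
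\end{lemma}

\begin{proof}
The complements of the sets $J\in\JJ(w)$ are the maximal simplices of a regular triangulation of the convex hull of $A$. We have $R=\Z[q_1^{\pm1},\dots,q_n^{\pm1}][N]$, and the ideal defining $V_w$ is the Stanley--Reisner ideal of this triangulation in the variables $1-q_i$. By Reisner's theorem, $V_w$ is reduced and Cohen--Macaulay. Its components $\{q_j=1,\ j\in J\}$ are finite of degree $|\det J|$ over $\Lambda$. Since $\Lambda$ is regular, $V_w$ is projective. Over a totally nonresonant parameter the components are \'etale and disjoint, because the $q_i$ of a circuit cannot all equal $1$.
\end{proof}

\section{The space of holomorphic solutions}

\subsection{Series solutions.}
Let $\gamma$ be totally nonresonant. For $z\in Z_w$ and $J=J(z)$ put
$$
\varphi_z=\sum_{s:\ e^{2\pi\ii s}=z}\frac{x^s}{\prod_i\Gamma(1+a_i(s))},\qquad
\mu(z)=\frac1{|\det J|\prod_{i\notin J}(1-q_i(z))}.
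$$
The series is supported where $a_j(s)\ge0$ for $j\in J$, that is, on a translate of the dual cone $C_J^\vee$. The $\varphi_z$ converge when $-\operatorname{Re}u$ lies deep in the chamber of $w$, and they form a basis of $\LL_\gamma$ there \cite{GKZ}. Thus
$$
\Phi_w(f)=\sum_{z\in Z_w}\mu(z)f(z)\varphi_z
$$
is an isomorphism from $V_w(\gamma)$ onto the solution space. The continuation $u\mapsto u+2\pi\ii b$ acts on $V_w(\gamma)$ as multiplication by $z^b$. These operators form the \emph{local monodromy group} of the chamber.

From now until the last step in the proof of Theorem~\ref{main}, $\gamma$ is real and \emph{very general}: it lies outside a countable union of proper algebraic subsets. Stirling's formula gives
\begin{equation}\label{stirling}
\Big|x^s\Big/\prod_i\Gamma(1+a_i(s))\Big|\le C(1+|s|)^C\,e^{\langle\operatorname{Re}u,s\rangle-h(s)},\qquad s\in M_\R .
\end{equation}

Let $\sigma$ be a cone with span $F$. Near a point of $O_\sigma^\circ$, the set $U$ is the product of a ball and punctured discs. So each solution has an expansion $\varphi=\sum\varphi_\alpha$, where $\varphi_\alpha$ is homogeneous of weight $\alpha\in F_\C^*$ with respect to $T_F$. A path in $O_\sigma^\circ$ lifts to a path in $U$ close to $O_\sigma$, and continuation along the lift commutes with $\varphi\mapsto\varphi_\alpha$. If $\sigma$ lies in the closure of the chamber of $w$, then $\varphi_{z,\alpha}$ is the part of the series $\varphi_z$ with $s|_F=\alpha$. We say that $z$ lies \emph{over} its restriction $\zeta$ to $N\cap F$.

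\subsection{Mellin--Barnes integrals and the crossing of a wall.}
Let $F$ be a hyperplane flat with primitive normal $l\in M$. Let $w_0$ be regular in $F$, and let $w_\pm$ be nearby vectors with $\pm\langle w_\pm,l\rangle>0$. Put
$$
P_\pm=\prod_{\pm\ell_i(l)>0}(1-q_i),\qquad
\eta=\sum_{\ell_i(l)>0}\ell_i(l),\qquad
W=\bigoplus_{0\le\langle b,l\rangle<\eta}\Lambda z^b .
$$
Grade $R$ by $l$. The extreme terms of $P_\pm$ are units whose degrees differ by $\eta$, so $R=W\oplus P_\pm R$. Since $P_\pm=0$ in $V_{w_\pm}$, both maps $W\to V_{w_\pm}$ are surjective.

\begin{proposition}\label{wall}
These two maps have the same kernel. They therefore define an isomorphism $\Pi\colon V_{w_+}\to V_{w_-}$, which sends $f$ to its remainder in $W$ modulo $P_+$. It represents the continuation from the chamber of $w_+$ to that of $w_-$, far out in the direction $-w_0$, along a path on which $\operatorname{Im}\langle u,l\rangle=-\pi(\eta-1)$.
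\end{proposition}

\begin{proof}
Call $\zeta$ \emph{special} if $q_j(\zeta)=1$ for all $j$ in a basis of $F$ whose cone contains $w_0$. The points of $Z_{w_\pm}$ over a special $\zeta$ are the $\eta$ zeros of $P_\pm$ on the curve of all $z$ over $\zeta$. The other points of $Z_{w_+}$ and $Z_{w_-}$ coincide. For them $w_0$ is interior to $C_{J(z)}$, so each $\varphi_{z,\alpha}$ is a finite sum and does not change along the path.

Let $\zeta=e^{2\pi\ii\alpha}$ be special and $f\in W$. On the line $s=s_0+\varsigma l$ where $s|_F=\alpha$, consider
$$
G(\varsigma)=\frac{f(e^{2\pi\ii s})\,x^s}{\prod_{b_i\notin F}\Gamma(1+a_i)(1-q_i)}
=\mathrm{const}\cdot f(e^{2\pi\ii s})\,x^s\prod_{b_i\notin F}\Gamma(-a_i).
$$
Up to a factor independent of the sign, $\Phi_{w_\pm}(f)_\alpha$ is $\mp2\pi\ii$ times the sum of the residues of $G$ at the poles coming from the $i$ with $\pm\ell_i(l)>0$. Both sums represent the integral of $G$ along an upward contour separating the two families of poles. For $f=z^b$ this integral converges when $|\operatorname{Im}\langle u,l\rangle+2\pi\langle b,l\rangle|<\pi\eta$, which holds on our path.

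So $\Phi_{w_+}(f)$ continues to $\Phi_{w_-}(f)$, and the two kernels agree for very general $\gamma$. By Lemma~\ref{free} they agree over $\Lambda$.
\end{proof}

\subsection{The invariant pairing.}
The following pairing is closely related to those of \cite{GM,Ve}.

\begin{proposition}\label{pairing}
The pairing $(f,g)=\sum_{z\in Z_w}\mu(z)f(z)g(z^{-1})$ between $V_w(\gamma)$ and $V_w(-\gamma)$ is invariant under monodromy.
\end{proposition}

\begin{proof}
For generic $\beta$, the holonomic dual of the $A$-hypergeometric system with parameter $\beta$ is the system with parameter $-\beta$, up to a lattice shift \cite{Wa}. Such a shift does not affect the monodromy \cite{Be1}, and duality commutes with direct images under finite coverings. Hence some perfect pairing between $\LL_\gamma$ and $\LL_{-\gamma}$ is invariant. Let $H_0$ be the group of loops composed of local monodromies and wall crossings. By Schur's lemma it suffices to show that $H_0$ preserves $(\,,)$ and acts irreducibly.

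Invariance under multiplications is clear. Let $f,g\in W$, and let $\zeta$ be special. The difference between the contributions of $Z_{w_+}$ and $Z_{w_-}$ over $\zeta$ is proportional to the sum of the residues of $f(z)g(z^{-1})/P_+P_-$ on the curve over $\zeta$, with respect to the invariant differential. This sum is zero, since the function vanishes at both ends of the curve.

An $H_0$-invariant subspace consists, in every chamber, of the functions supported on some subset of $Z_w$. The map $\Pi$ is the identity over a nonspecial $\zeta$. So whether $z$ belongs to the subset does not depend on $w\in C_{J(z)}$. Over a special $\zeta$, the maps $\Pi^{\pm1}$ are Lagrange interpolations between disjoint sets of nodes, so their matrices have no zero entries. Hence the subsets contain all or none of the points $z$ on any given component of a curve $\{q_j=1,\ j\in J_0\}$, where $J_0$ is independent and $|J_0|=r-1$.

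These curves connect all points. Indeed, moving along the curve for $J\setminus\{j\}$ we can exchange $j$ for any index that gives a new basis. We can also add to $s$ the $j$th vector of the basis dual to $J$, and such steps reach all points with the same $J$.
\end{proof}

\section{Explicit monodromy calculation for a flag}

\subsection{Flags and twists.}
Non-splitting flags were introduced in the study of dual defect, see \cite{DFS,CC}.

\begin{definition}
A \emph{flag} consists of the following data:
\begin{itemize}
\item flats $F_0\subset F_1\subset\dots\subset F_k=N_\R$ with $k\ge1$ and $\dim F_j=\dim F_0+j$, such that $\kappa_j:=\kappa_{F_j}\notin F_{j-1}$ for $0<j<k$;
\item a vector $w_0$ regular in $F_0$, and an auxiliary vector $\kappa_k\notin F_{k-1}$.
\end{itemize}
Its chamber is that of $w=w_0+\delta\kappa_1+\dots+\delta^k\kappa_k$ for small $\delta>0$.
\end{definition}

Grade $\Lambda[N\cap F_j]$ by the surjection $\deg_j\colon N\cap F_j\to\Z$ which vanishes on $F_{j-1}$ and is positive in the direction of $\kappa_j$. Let $I_j^\pm$ be the set of $i$ with $b_i\in F_j$ and $\pm\deg_jb_i>0$, and put $I^\pm=\bigcup_jI_j^\pm$.

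For $g\in\Lambda[N\cap F_j]$, expand $g/\prod_{i\in I_j^+}(1-q_i)$ in increasing and in decreasing degrees. Let $\chi_j(g)\in\Lambda[N\cap F_{j-1}]$ be the degree zero part of the first expansion minus that of the second. Put
$$
\chi=\chi_1\circ\dots\circ\chi_k,\qquad
Q=\prod_{i\in I^-}(1-q_i^{-1}),\qquad
\omega=\prod_{b_i\notin F_0}(-q_i)\in\Lambda[N\cap F_0].
$$

\begin{definition}
The \emph{twist} of the flag is the operator $S(f)=f-Q\,\chi(f)$.
\end{definition}

It depends only on the flats, on the component of the set of regular vectors of $F_0$ containing $w_0$, and on the side of $F_{k-1}$ containing $\kappa_k$. So there are finitely many twists. Call $z\in Z_w$ \emph{adapted} if $Q(z)\ne0$.

\begin{lemma}\label{chi}
{\rm(1)} A point $z$ is adapted if and only if $J(z)=J_0\cup\{i_1,\dots,i_k\}$, where $i_j\in I_j^+$ and $J_0$ is a basis of $F_0$ whose cone contains $w_0$. If $\zeta$ is the restriction of an adapted point to $N\cap F_0$, then
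\begin{equation}\label{res}
\chi(f)(\zeta)=\sum_{z\text{ adapted over }\zeta}\frac{f(z)}{\prod_j\deg_jb_{i_j}\cdot\prod_{i\in I^+\setminus J(z)}(1-q_i(z))}.
\end{equation}

{\rm(2)} We have $\chi(Q)=1+(-1)^k\omega^{-1}$.

{\rm(3)} The twist induces an automorphism of $V_w$.
\end{lemma}

\begin{proof}
(1) The point $z$ is adapted if and only if $J=J(z)$ misses $I^-$. In that case each $b_i$, $i\in J$, lies in $F_0$ or is positive at its level of the flag. Since $w_0\in C_J$, it lies in the cone of those in $F_0$, and these form a basis by regularity. Modulo $F_0$ the cone $C_J$ contains $\kappa_1$, so $J$ meets $I_1^+$, and so on. Conversely, every $J$ of the stated form belongs to $\JJ(w)$. Formula \eqref{res} is the residue theorem, applied $k$ times.

(2) Let $Q_j$ be the part of $Q$ indexed by $I_j^-$, and let $\omega_j$ be the part of $\omega$ indexed by $I_j^+\cup I_j^-$. Let $\eta_j^\pm$ be the sum of the $|\deg_jb_i|$ over $I_j^\pm$. Since $\eta_k^+=\eta_k^-$, we get $\chi_k(Q_k)=1-\omega_k^{-1}$. For $j<k$, the monomial $\Omega=(\omega_{j+1}\cdots\omega_k)^{-1}$ has exponent $\kappa_j$, whose degree is $\eta_j^+-\eta_j^->0$. Hence $\chi_j(Q_j)=1$ and $\chi_j(Q_j\Omega)=-\Omega\omega_j^{-1}$. The claim follows by descending induction on $j$.

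(3) By (1), the values of $Q\chi(f)$ on $Z_w$ depend only on those of $f$. By Lemma~\ref{free}, $S$ descends to $V_w$. It is invertible because $\chi$ is $\Lambda[N\cap F_0]$-linear and $1-\chi(Q)$ is a unit.
\end{proof}

\subsection{A singular point on the boundary of the domain of convergence.}
For $0\le j<k$, let $\Theta_j$ be the cone of real $\lambda\in F_j^\perp$ such that $\pm\ell_i(\lambda)>0$ whenever $i\in I^\pm$ and $b_i\notin F_j$. Put
$$
K_j=\overline\Theta_j\cup\bigcup_{J\in\JJ(w)}(C_J^\vee\cap F_j^\perp),\qquad
\Omega_j=\{\xi\in N_\R/F_j:\ \langle\xi,m\rangle<h(m)\text{ on }K_j\setminus0\}.
$$
For small $\delta$, which we now fix, $w$ is positive on $K_j\setminus0$. Also $\kappa_{j+1}$ is nonnegative on $K_j$, and for $j+1<k$ it vanishes there exactly on $K_{j+1}$.

The set $\Omega_j$ is open and convex. By \eqref{stirling}, all the series $\varphi_{z,\alpha}$ with $\alpha\in F_j^*$ converge for $\operatorname{Re}u\in\Omega_j$ (compare \cite{PST}). We call $\lambda\in\Theta_j$ \emph{exposed} if the point $\xi_j(\lambda)=\sum_{b_i\notin F_j}b_i\log|\ell_i(\lambda)|$ satisfies $\langle\xi_j(\lambda),m\rangle<h(m)$ for all $m\in K_j\setminus\R_{\ge0}\lambda$.

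\begin{lemma}\label{exposed}
Each $E_{F_j}$, $j<k$, is a hypersurface, and each $\Theta_j$ contains exposed vectors. If $j+1<k$ and $\lambda'\in\Theta_{j+1}$ is exposed, then the exposed vectors of $\Theta_j$ in any neighborhood of $\lambda'$ are Zariski dense in $F_j^\perp$.
\end{lemma}

\begin{proof}
For $j=k-1$ the set $K_j$ is a ray and there is nothing to prove. For the inductive step, lift $\xi_{j+1}(\lambda')$ to $\xi'\in N_\R/F_j$ and normalize $\langle w,\lambda'\rangle=1$. For $\xi=\xi'-L\kappa_{j+1}$, minimize $h(m)-\langle\xi,m\rangle$ on the compact set $K_j\cap\{\langle w,m\rangle=1\}$. As $L\to\infty$, the minimum points tend to $\lambda'$.

Put $t=\langle\kappa_{j+1},m\rangle$. Near $\lambda'$ the set $K_j$ is the half-space $t\ge0$, its interior is $\Theta_j$, and $h$ is the sum of $t\log t$ and a smooth function. Since $t\log t$ has slope $-\infty$ at zero, the minimum points lie in $\Theta_j$ for large $L$. The same then holds for all $\xi$ in an open set.

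The minimum value $g(\xi)$ is concave, hence differentiable almost everywhere, and at such $\xi$ the minimum point $\lambda$ is unique. Then $\xi+g(\xi)w=\xi_j(\lambda)$ and $\lambda$ is exposed. These points fill almost all of an open piece of the hypersurface $\partial\Omega_j$. As $\xi_j$ is smooth and homogeneous of degree zero, the corresponding rays have positive measure, and $\xi_j$ has generic rank $\dim F_j^\perp-1$.
\end{proof}

\subsection{The monodromy around this point.}
We may assume that $w_0$ is in the relative interior of a cone $\sigma$ of the fan which spans $F_0$. Let $\lambda\in\Theta_0$ be exposed and general. Put $\xi=\xi_0(\lambda)$ and $u_*=\xi+\pi\ii\sum_{i\in I^-}b_i$. Then $p=e^{u_*}=\psi_{F_0}(\lambda)$ is a general point of $E_{F_0}/T_\sigma$.

Consider the loop that comes along the ray $u_*-aw$ from $a\gg0$, turns once clockwise around $a=0$, and returns. Lift it to $U$ close to $O_\sigma$. The ray lies over $\Omega_0$, where the series converge, so any detours needed to avoid $D_\sigma$ have no effect.

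\begin{proposition}\label{twist}
This loop acts on $V_w(\gamma)$ by the twist $S$.
\end{proposition}

\begin{proof}
Write $F=F_0$ and fix $\alpha=s_0|_F$. The functions $x^{-s_0}\varphi_{z,\alpha}$ satisfy the system \eqref{sys} for the images of the $b_i\notin F$ in $N/(N\cap F)$, with parameters $a_i(s_0)$. We restrict this system to the transversal line $u_*-\C w$. By Lemma~\ref{sing}(2) and the Cauchy--Kovalevskaya theorem \cite{Kas}, we get an ordinary system with the same solutions and with multiplicity at most one at $a=0$. Such a singularity is regular, and the solutions holomorphic at it form a subspace of codimension at most one.

If $z$ is not adapted, then $\lambda\notin C_{J(z)}^\vee$. Since $\lambda$ is exposed, \eqref{stirling} shows that $\varphi_{z,\alpha}$ is holomorphic at $p$.

Let $z$ be adapted and lie over $\zeta=e^{2\pi\ii\alpha}$. Assume that $a_j(s_0)\ge0$ for $j\in J_0$, since otherwise $\varphi_{z,\alpha}=0$. The terms outside a narrow cone around $\lambda$ again give a function holomorphic at $p$. Inside the cone we use
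$$
\frac1{\Gamma(1+a_i)}=\frac{1-q_i}{2\pi\ii}\,e^{-\pi\ii a_i}\,\Gamma(-a_i),\qquad i\in I^-,
$$
and Stirling's formula. With $P^-=\prod_{i\in I^-}(1-q_i)$, the term $s=s_0+m$ at $u=u_*-aw$ becomes
$$
c_\alpha P^-(z)\,e^{-a\langle w,s\rangle}\,e^{\langle\xi,m\rangle-h(m)}
\prod_{b_i\notin F}|\ell_i(m)|^{-a_i(s_0)-1/2}\,\big(1+O(1/|m|)\big).
$$
Here $c_\alpha\neq0$ does not depend on $z$, and $m$ runs over a coset of $M\cap F^\perp$ determined by $z$.

The function $h(m)-\langle\xi,m\rangle$ has its minimum along the ray of $\lambda$. The minimum is transversally nondegenerate, because $\psi_F$ is an immersion at $[\lambda]$. Differentiate $K$ times with respect to $a$, for large $K$, and rescale $m$ by $a$ along $\lambda$ and by $\sqrt a$ across it. The series becomes a Riemann sum for a convergent integral of Gaussian type, which is positive and independent of the coset. Thus, as $a\downarrow0$,
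$$
\partial_a^K\varphi_{z,\alpha}\sim c'_\alpha P^-(z)\,a^{\rho-K},\qquad
\rho=\sum_{b_i\notin F}\Big(a_i(s_0)+\frac12\Big)-\frac{k+1}2 ,
$$
with $c'_\alpha\ne0$ independent of $z$. We have $e^{2\pi\ii\rho}=(-1)^{k+1}\omega(\zeta)$, and this differs from $1$ for very general $\gamma$.

Hence $\Phi_w(f)_\alpha$ is holomorphic at $p$ if and only if $\sum\mu(z)P^-(z)f(z)=0$, the sum being taken over the points above $\zeta$. By \eqref{res} this means $\chi(f)(\zeta)=0$.

The counterclockwise monodromy $B$ commutes with the action of $N\cap F$. So it preserves the block of functions supported over each $\zeta$. On a block without adapted points it is the identity, and so is $S$. On any other block it fixes the kernel of $\chi$, and it acts on the one-dimensional quotient by $(-1)^{k+1}\omega(\zeta)$.

The same statements hold for $-\gamma$. By Proposition~\ref{pairing}, the image of $B-1$ on our block is orthogonal to the vectors fixed for $-\gamma$. For adapted $z$ we have
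$$
\mu(z)Q(z)=\frac{c(\zeta)}{\prod_j\deg_jb_{i_j}\cdot\prod_{i\in I^+\setminus J(z)}(1-q_i(z)^{-1})},\qquad c(\zeta)\ne0 .
$$
So on this block the functional $(Q,\cdot)$ is proportional to the functional $\chi$ for $-\gamma$, and the image of $B-1$ is spanned by $Q$. Therefore $B^{-1}=1-c\,Q\chi$ on the block, for some constant $c$. Comparing the nontrivial eigenvalue with Lemma~\ref{chi}(2) gives $c=1$.
\end{proof}

\section{Loops in the complement of the singular hypersurface}

This section is topological. To avoid base points we speak of sections of a locally constant sheaf of sets $\SSS$ on $U$. A family of loops generates $\pi_1(U)$ precisely when, for every $\SSS$, each germ invariant under these loops extends to a section on $U$.

By a section near a point of $X$ we mean a section over the trace on $U$ of a neighborhood of that point. On $O_\sigma^\circ$ such germs form a locally constant sheaf $\SSS_\sigma$.

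We use a standard fact in the style of Zariski and van Kampen.

\begin{lemma}\label{zar}
Let $C$ be a disc or $\C^*$, let $P$ be a connected complex manifold, and let $Z\subset C\times P$ be a hypersurface which is proper and finite over $P$. Consider a locally constant sheaf on $(C\times P)\setminus Z$, and a section of it along the graph of a continuous map $P\to C$ that avoids $Z$. If the section extends to $(C\times P')\setminus Z$ for some nonempty open $P'\subset P$, then it extends to $(C\times P)\setminus Z$.
\end{lemma}

\begin{proof}
Away from a proper analytic subset of $P$, the complement of $Z$ is a fiber bundle with connected fiber. Its fundamental group is generated by those of the graph and of one fiber, and it maps onto the fundamental group of $(C\times P)\setminus Z$.
\end{proof}

\begin{definition}
A \emph{terminal pair} $(\sigma,F')$ consists of a cone $\sigma$ whose span $F$ is a flat, and a proper flat $F'\supset F$ such that $\dim F'=\dim F+1$, $\kappa_{F'}\notin F$, and $E_{F'}$ is a hypersurface. We denote by $\tau\subset F'$ the cone that has $\sigma$ as a facet and lies on the side of $\kappa_{F'}$.
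\end{definition}

\begin{lemma}\label{ring}
Let $(\sigma,F')$ be a terminal pair and $p'=\psi_{F'}(\lambda')$ a general point of $E_{F'}/T_\tau$. There are coordinates $v,y,\dots$ on $\overline O_\sigma$ at $p'$ in which $O_\tau$, $E_{F'}$ and $E_F$ are given by $y=0$, $v=0$ and $y=v^d$, for some $d\ge1$. No other component of $D_\sigma$ approaches $p'$.
\end{lemma}

\begin{proof}
The last claim follows from Lemma~\ref{limits}(1). The proof of that lemma also shows that $\psi_F(\lambda)\to p'$ forces $[\lambda]\to[\lambda']$.

Choose $m\in M\cap F^\perp$ which takes the value $1$ on the generator of $(N\cap F')/(N\cap F)$ on the side of $\kappa_{F'}$. Put $d=\langle\kappa_{F'},m\rangle$ and $y=x^m$. Let $v$ be a local equation of $E_{F'}$ pulled back from $O_\tau$. Write $\lambda=\lambda''+tm$ with $\lambda''\in F'^\perp$ near $\lambda'$. At $\psi_F(\lambda)$, the function $y$ is $t^d$ times a unit. The image of $\psi_F(\lambda)$ in $O_\tau$ is holomorphic in $(\lambda'',t)$, and its logarithmic derivative with respect to $t$ at $t=0$ pairs with $\lambda''$ to
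\begin{equation}\label{slope}
\sum_{b_i\notin F'}\ell_i(m)=-d .
\end{equation}
By Lemma~\ref{sing}(1), $v$ is $t$ times a unit, and the projection of the branch to $O_\tau$ is a local isomorphism. So the branch is a graph $y=v^d\cdot\text{unit}$, and we absorb the unit into $y$.
\end{proof}

Up to homotopy, the functions $v$ and $y/v^d$ identify the local complement with $\C^*\times(\C\setminus\{0,1\})$. A section of $\SSS_\sigma$ along $O_\tau^\circ$ extends to the region $0<|y|<|v|^d$. A small loop around $y=v^d$, reached from within this region, will be called a \emph{terminal meridian}. The section extends to the whole local complement if and only if it is invariant under one terminal meridian.

\begin{theorem}\label{gen}
Let $s$ be a section of $\SSS$ along the union of the strata $O_\sigma^\circ$ of dimension at most one. Assume that for every terminal pair $(\sigma,F')$ the following holds: if $s$ extends along $\overline O_\sigma\setminus(O_\sigma\cup\overline D)$, then the extension is invariant under a terminal meridian. Then $s$ extends to $U$.
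\end{theorem}

Thus $\pi_1(U)$ is generated by loops near the invariant curves of $X$ and by one meridian for each terminal pair.

\begin{proof}
We extend $s$ to the strata in order of increasing dimension. Let $Y=\overline O_\sigma$ have dimension at least two, put $\partial Y=Y\setminus O_\sigma$, and suppose that $s$ is defined along $\partial Y\setminus\overline D$. Call $p\in\partial Y$ \emph{good} if $\SSS_\sigma$ has a section near $p$ which agrees with $s$ at the nearby points of $\partial Y\setminus\overline D$. Such a germ is unique. The good points form an open set containing $\partial Y\setminus\overline D$.

\smallskip
\emph{Propagation.} Let $p\in D_\tau$ with $\tau\supsetneq\sigma$. Choose coordinates $(v,y_1,y_2,\dots)$ on a small polydisc in $Y$ centered at $p$, with two properties: $\partial Y$ is a union of hyperplanes $y_j=0$, and the disc $y=0$ lies in $O_\tau$ and meets $\overline D$ only at $p$. Apply Lemma~\ref{zar} to the discs $y=\mathrm{const}$ that are not in $\partial Y$, with the section given by $s$ at a boundary point $v=\epsilon$. It shows that $p$ is good as soon as one disc $y=\mathrm{const}$ contained in $\partial Y$ consists of good points. This has two consequences.

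(a) If $p$ is a smooth point of $D_\tau$, the nearby discs in $O_\tau$ can be taken to meet $D_\tau$ once. So goodness is constant on the smooth points of $D_\tau$ that lie on a given component. We may therefore speak of good components.

(b) Let $\sigma\subsetneq\tau'\subset\tau$. Then $p$ is good if and only if all components of $D_{\tau'}$ whose closures contain $p$ are good. One direction is openness. For the other, take a general disc in $O_{\tau'}$.

\smallskip
\emph{All components are good.} We show by induction on $\dim F'$ that a hypersurface $E_{F'}/T_\tau$ is good for every $\tau$ with $\sigma\subsetneq\tau\subset F'$. By Lemma~\ref{limits}(1), a component $E_F/T_\sigma$ of $D_\sigma$ can approach a general point of it only if $F\subset F'$.

Call $\tau$ \emph{clean} if this happens only for $F=F'$. Then $\overline D\cap Y$ is locally the product of a smooth hypersurface of $O_\tau$ with the normal directions, and the component is good. By Lemma~\ref{limits}(2), every $\tau$ is clean if $\kappa_{F'}$ lies in the span of $\sigma$. Otherwise, the same lemma shows that $\tau$ is clean if its relative interior contains $w_0-\epsilon\kappa_{F'}$, where $w_0$ is interior to $\sigma$ and $\epsilon>0$ is small. So there is always a clean cone.

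Suppose that $\dim F'-\dim\sigma\ge2$. The cones $\tau$ then subdivide a connected sphere. By (b) and the induction hypothesis, the component given by $F'$ is good for $\tau$ if and only if it is good for a face $\tau'\supsetneq\sigma$ of $\tau$. Hence it is good for all $\tau$.

Suppose that $\dim F'-\dim\sigma=1$. Then there are two cones $\tau$. Each of them is clean or belongs to a terminal pair, and in the latter case the component is good by hypothesis.

\smallskip
\emph{Extension to the interior.} By (b) with $\tau'=\tau$, all points of $\partial Y$ are good. So $s$ extends to the complement in $O_\sigma^\circ$ of a compact polyannulus. Write $O_\sigma=\C^*\times P$, using a general one-parameter subgroup, so that $D_\sigma$ is proper and finite over $P$. As $\dim P\ge1$, the section is already defined on the fibers over a nonempty open subset of $P$. It is also defined along a graph near one end of $\C^*$. Lemma~\ref{zar} extends it to $O_\sigma^\circ$.
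\end{proof}

\section{The monodromy group}

We can now state the main result.

\begin{theorem}\label{main}
Let $\gamma$ be admissible and let $w$ lie in a chamber. The map $\Phi_w$, extended in $\gamma$ by continuity, identifies $V_w(\gamma)$ with the solution space $\LL_\gamma$. Under this identification, the monodromy group consists exactly of the automorphisms of $V_w(\gamma)$ obtained by composing the following maps between the spaces $V_{w'}(\gamma)$, and their inverses:
\begin{enumerate}
\item the multiplications by $z^b$, $b\in N$;
\item the wall crossings $\Pi$;
\item the twists $S(f)=f-Q\chi(f)$ of the flags of length $k\ge2$.
\end{enumerate}
\end{theorem}

To obtain a finite set of generators, fix for each chamber one composite of wall crossings leading to it from $w$, and use these to transport the operators (1)--(3) to $V_w$. In (1) it suffices to let $b$ run over a basis of $N$. For $r=1$ there are no twists, and we recover Levelt's companion matrices of $P_+$ and $P_-$.

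\begin{proof}
The proof has three steps. In the first two we treat all very general real $\gamma$ simultaneously, which is possible because none of our paths depends on $\gamma$. Let $H\subset\prod_\gamma GL(V_w(\gamma))$ be the group described in the theorem. By Propositions~\ref{wall} and~\ref{twist}, it is contained in the monodromy group.

Let $\SSS$ be the locally constant sheaf of families of isomorphisms $V_w(\gamma)\to\LL_\gamma$, taken modulo $H$. The opposite inclusion amounts to the statement that the class of $\Phi_w$ extends to a section of $\SSS$ on $U$.

\smallskip
\emph{Step 1. The invariant curves.} Compose $\Phi_{w'}$ with any composite $V_w\to V_{w'}$ of the maps (1)--(3). This gives a well-defined section $s$ of $\SSS$ near each fixed point of $X$.

Let $O_\sigma$ be an invariant curve. If the span of $\sigma$ is not a flat, both ends of the curve belong to one chamber, and the series converge along the whole curve. Otherwise $O_\sigma^\circ$ is $\C^*$ minus a point. Its fundamental group is generated by the loops around the two ends, joined by the path of Proposition~\ref{wall}, and the two sections agree along that path. So $s$ is defined along all strata of dimension at most one.

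\smallskip
\emph{Step 2. The terminal meridians.} Let $(\sigma,F')$ be a terminal pair, and suppose that $s$ extends as in Theorem~\ref{gen}. By \cite{DFS}, the variety $E_{F'}$ is a hypersurface only if $F'$ is the first member of a non-splitting chain of flats ending in $N_\R$. So there is a flag with $F_0$ equal to the span of $\sigma$, with $F_1=F'$, and with $w_0$ interior to $\sigma$. In this step $w$ denotes the vector of that flag.

Choose a general exposed $\lambda'\in\Theta_1$. Take the coordinates of Lemma~\ref{ring} at $p'=\psi_{F_1}(\lambda')$, with $v$ real on real points and increasing in the direction $-w$. Fix a small $a_0>0$. Then use Lemma~\ref{exposed} to choose a general exposed $\lambda\in\Theta_0$ very close to $\lambda'$.

The point $p=\psi_{F_0}(\lambda)=e^{u_*}$ lies on the branch $y=v^d$. By \eqref{slope} and $\langle w,\lambda'\rangle>0$, it has $v>0$. On the segment $u_*-aw$, $0<a\le a_0$, the small positive function $v$ increases at a rate bounded below, while $\log|y|$ has bounded derivative. So the segment lies in the region $|y|<|v|^d$, and the turn around $a=0$ is a terminal meridian.

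All series converge over $\Omega_0$. The section given near the fixed point of the chamber therefore extends to the part of $O_\sigma^\circ$ over $\Omega_0$. This part contains the trace on $O_\sigma^\circ$ of a neighborhood of the part of $O_\tau^\circ$ over $\Omega_1$. The latter is connected, so the extension agrees with $s$ along it. The end $a=a_0$ of our segment is as close as we wish to its point $p'e^{-a_0w}$. Hence the section on the segment is the one obtained by continuation along the ray $u_*-aw$.

By Proposition~\ref{twist} the meridian acts by a twist, so it preserves $s$. Theorem~\ref{gen} now shows that $H$ is the whole monodromy group.

\smallskip
\emph{Step 3. Admissible parameters.} We have shown that the monodromy of each loop is given by one word in the maps (1)--(3) for all very general real $\gamma$, and conversely.

The admissible parameters form a connected open set, over which the rank of the system is constant. Off the union of the $E_F$ the family of systems is $\mathcal O$-coherent, by the proof of Lemma~\ref{sing}. So the solution spaces form a holomorphic vector bundle of rank $\nu$ over this open set, with holomorphic monodromy. By Lemma~\ref{free}, the spaces $V_w(\gamma)$ also form a bundle of rank $\nu$. It suffices to show that $\Phi_w$ extends to an isomorphism of these bundles, since our identities then persist by analytic continuation.

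This is known for totally nonresonant $\gamma$. By Hartogs' theorem we need only consider a general point $\gamma^0$ of a hyperplane $\sum c_i\gamma_i\in\Z$ given by one circuit. Near $\gamma^0$, the bundle $V_w$ is the direct sum of its localizations at the points $z\in Z_w(\gamma^0)$. Different points give series with different exponents, so we treat them separately.

The set $I=\{i:q_i(z)=1\}$ has $r$ or $r+1$ elements, and only the second case needs attention. Then $I$ contains the circuit. The sets $J\in\JJ(w)$ inside $I$ correspond to the endpoints of
$$
\Big\{v\in\R_{\ge0}^I:\ \sum v_ib_i=w\Big\},
$$
which is a segment or a ray in the direction $c$. Put $\epsilon=\sum c_i(\gamma_i-\gamma_i^0)$.

Suppose that $c$ has entries of both signs. There are two sets $J_1=I\setminus\{j_1\}$ and $J_2=I\setminus\{j_2\}$, and they give two points $z_1,z_2$ which tend to $z$. The localization has the basis $1$, $1-q_{j_1}$. Both $\varphi_{z_1}$ and $\varphi_{z_2}$ tend to $\varphi_z$. This limit is nonzero, because the inequalities $a_i(s)\ge0$, $i\in I$, hold on a translate of an open cone. By Cramer's rule, $\mu(z_1)$ and $\mu(z_2)$ have simple poles at $\epsilon=0$ with opposite residues. Hence both basis vectors have holomorphic images. At $\epsilon=0$ the image of $1-q_{j_1}$ is a nonzero multiple of $\varphi_z$. The image of $1$ is $\varphi_z$ times a nonzero linear function of $u$, plus a series without logarithms. These two images are independent.

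Suppose that $c\ge0$. There is one set $J=I\setminus\{j\}$, the localization has the basis $1$, and $\mu$ has a simple pole at $\epsilon=0$. At $\gamma^0$, no exponent $s$ of the series has $a_i(s)\ge0$ for all $i\in I$, for otherwise
$$
\sum c_i\gamma_i^0=\sum c_ia_i(s)\in\Z_{\ge0}.
$$
So every term of the series has a simple zero at $\epsilon=0$, coming from $1/\Gamma(1+a_j)$. The image of $1$ is therefore holomorphic and nonzero.
\end{proof}

If a system has a Mellin--Barnes basis in the sense of \cite{Be2}, all its solutions are holomorphic on the real subspace $N_\R+\ii\vartheta$ for $\vartheta$ in some open set. Beukers' group is generated by the local monodromy groups, transported along such a subspace. The following statement therefore proves his conjecture for $r=2$.

\begin{corollary}\label{beukers}
Let $r=2$. Suppose that all solutions continue holomorphically to the plane $N_\R+\ii\vartheta$ for $\vartheta$ in a nonempty open set. Then the local monodromy groups, transported along this plane, generate the monodromy group.
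\end{corollary}

\begin{proof}
Let $\SSS$ be the sheaf of frames of $\LL_\gamma$ modulo the group so generated. It has a section $s$ on the plane and near the fixed points. For general $\vartheta$ the boundary of the plane joins the two ends of each invariant curve, so $s$ is defined along $X\setminus(T\cup\overline D)$.

On the curve $E_0$, the map $\Arg=\operatorname{Im}u$ is a local diffeomorphism except at real points and singular points, by Lemma~\ref{sing}(1). The images of these points form a discrete set. Move $\vartheta$ along a general ray, avoiding this set and the arguments of all singular points of $D$, as well as the intersections of the lines $\Arg E_F$, $\dim F=1$. Between two of these lines, the plane meets $D$ in finitely many points which neither collide nor escape to infinity. So $s$ extends as the plane moves.

Suppose that $\vartheta$ arrives at a line of $\Arg E_F$. The plane then meets $E_F$ in a real line that avoids the other components of $D$. The end of this line opposite to $\kappa_F$ is clean in the sense of the proof of Theorem~\ref{gen}, and both ends are clean if $\kappa_F=0$. So $s$ is invariant under the meridian of $E_F$ reached from the earlier planes, at that end and hence along the whole line.

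At the other end we use the coordinates of Lemma~\ref{ring}. Up to errors that vanish at $p'$, the earlier planes sweep out a half-plane in $v$, with $\arg y$ fixed and general. If $d\ge2$, this half-plane contains a root of $v^d=y$. If $d=1$, then $s$ is invariant under a large and a small circle around $v=0$, joined within the half-plane. In both cases $s$ is invariant under a terminal meridian.

Thus $s$ extends to a neighborhood of the closure of the plane, and $\vartheta$ can move on. A general ray crosses $\Arg E_F$ for every $F$, so Theorem~\ref{gen} applies.
\end{proof}

\begin{example}\label{ex}
Let $r=2$, and let the $b_i$ be $d$ copies each of $e_1$, $e_2$ and $-e_1-e_2$, in this order. For $w$ in the positive quadrant,
$$
V_w=\Lambda[z_1^{\pm1},z_2^{\pm1}]\Big/\Big(\prod_{i\le d}(1-t_iz_1),\ \prod_{d<i\le2d}(1-t_iz_2)\Big).
$$
The flag $0\subset\R e_1\subset\R^2$ with $\kappa_2=e_2$ gives the reflection
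$$
S(f)=f-\chi(f)\prod_{i>2d}(1-t_i^{-1}z_1z_2).
$$
Its nontrivial eigenvalue is $(-1)^{d+1}(t_1\cdots t_{3d})^{-1}$. For $d=2$ the system is Appell's $F_4(a,b;c,c')$, with $\gamma=(0,c-1,0,c'-1,-a,-b)$. We recover the classical exponent $c+c'-a-b-\frac12$ along the singular conic.

For $d=3$ the twists cannot be omitted. The singular curve is the zero set of
$$
\Delta=(1+x_1+x_2)^3-27x_1x_2 .
$$
A loop composed of local monodromies and wall crossings stays close to the three coordinate lines of $\mathbb P^2$ and away from the line $1+x_1+x_2=0$. There $\Delta/(1+x_1+x_2)^3$ is close to $1$, so the winding number of $\Delta$ along the loop is divisible by $3$. On the other hand, the determinants of $z_1$, $z_2$ and $S$ are
$$
(t_1t_2t_3)^{-3},\qquad(t_4t_5t_6)^{-3},\qquad(t_1\cdots t_9)^{-1}.
$$
For very general $\gamma$ these are multiplicatively independent, so the determinant of the monodromy determines the winding number. That number is $\pm1$ for the loop giving $S$. Hence the operators (1) and (2) of Theorem~\ref{main} generate a proper subgroup.
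\end{example}

\begin{thebibliography}{99}
\bibitem{Ad} A.~Adolphson, \emph{Hypergeometric functions and rings generated by monomials}, Duke Math. J. 73 (1994), 269--290.
\bibitem{AHK} P.~S.~Aspinwall, R.~P.~Horja, R.~L.~Karp, \emph{Massless D-branes on Calabi--Yau threefolds and monodromy}, arXiv:hep-th/0209161.
\bibitem{APW} P.~S.~Aspinwall, M.~R.~Plesser, K.~Wang, \emph{Mirror symmetry and discriminants}, arXiv:1702.04661.
\bibitem{Be1} F.~Beukers, \emph{Irreducibility of A-hypergeometric systems}, Indag. Math. 21 (2011), 30--39.
\bibitem{Be2} F.~Beukers, \emph{Monodromy of A-hypergeometric functions}, J. Reine Angew. Math. 718 (2016), 183--206.
\bibitem{BH} F.~Beukers, G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.
\bibitem{BoH} L.~Borisov, R.~P.~Horja, \emph{Mellin--Barnes integrals as Fourier--Mukai transforms}, Adv. Math. 207 (2006), 876--927.
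\bibitem{CC} R.~Curran, E.~Cattani, \emph{Restriction of A-discriminants and dual defect toric varieties}, J. Symbolic Comput. 42 (2007), 115--135.
\bibitem{DM} P.~Deligne, G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.
\bibitem{DFS} A.~Dickenstein, E.~M.~Feichtner, B.~Sturmfels, \emph{Tropical discriminants}, J. Amer. Math. Soc. 20 (2007), 1111--1133.
\bibitem{DKK} C.~Diemer, L.~Katzarkov, G.~Kerr, \emph{Symplectomorphism group relations and degenerations of Landau--Ginzburg models}, arXiv:1204.2233.
\bibitem{FM} J.~Forsg\aa rd, L.~F.~Matusevich, \emph{A Zariski theorem for monodromy of A-hypergeometric systems}, arXiv:2005.00275.
\bibitem{GKZ} I.~M.~Gelfand, A.~V.~Zelevinsky, M.~M.~Kapranov, \emph{Hypergeometric functions and toral manifolds}, Funct. Anal. Appl. 23 (1989), 94--106; correction, 27 (1993), 295.
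\bibitem{Go} Y.~Goto, \emph{The monodromy representation of Lauricella's hypergeometric function $F_C$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 16 (2016).
\bibitem{GM} Y.~Goto, S.-J.~Matsubara-Heo, \emph{Homology and cohomology intersection numbers of GKZ systems}, Indag. Math. 33 (2022).
\bibitem{HHP} M.~Herbst, K.~Hori, D.~Page, \emph{Phases of $\mathcal N=2$ theories in $1+1$ dimensions with boundary}, arXiv:0803.2045.
\bibitem{Ho} R.~P.~Horja, \emph{Hypergeometric functions and mirror symmetry in toric varieties}, arXiv:math/9912109.
\bibitem{HK} R.~P.~Horja, L.~Katzarkov, \emph{Discriminants and toric K-theory}, arXiv:2205.00903.
\bibitem{HZ} J.~Huang, P.~Zhou, \emph{GKZ discriminant and multiplicities}, arXiv:2206.14778.
\bibitem{Kap} M.~M.~Kapranov, \emph{A characterization of A-discriminantal hypersurfaces in terms of the logarithmic Gauss map}, Math. Ann. 290 (1991), 277--285.
\bibitem{Kas} M.~Kashiwara, \emph{Systems of microdifferential equations}, Birkh\"auser, 1983.
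\bibitem{Ki} A.~Kite, \emph{Fundamental group actions on derived categories of toric Calabi--Yaus}, PhD thesis, King's College London.
\bibitem{MH} S.-J.~Matsubara-Heo, \emph{Global analysis of GG systems}, Int. Math. Res. Not. (2022).
\bibitem{PST} M.~Passare, T.~Sadykov, A.~Tsikh, \emph{Singularities of hypergeometric functions in several variables}, Compos. Math. 141 (2005), 787--810.
\bibitem{ST} T.~Sadykov, S.~Tanab\'e, \emph{Maximally reducible monodromy of bivariate hypergeometric systems}, arXiv:1309.1564.
\bibitem{SV} \v S.~\v Spenko, M.~Van den Bergh, \emph{Perverse schobers and GKZ systems}, arXiv:2007.04924.
\bibitem{Ve} C.~Verschoor, \emph{On the monodromy invariant Hermitian form for A-hypergeometric systems}, arXiv:2011.00707.
\bibitem{Wa} U.~Walther, \emph{Duality and monodromy reducibility of A-hypergeometric systems}, Math. Ann. 338 (2007), 55--74.
\end{thebibliography}

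\end{document}
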